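\documentclass[preprint,11pt]{elsarticle}
\usepackage{amsmath,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}{Corollary}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}{Lemma}[section]
\newcommand{\E}{\mathbf{E}}
\newcommand{\PP}{\mathbf{P}}
\newcommand{\R}{\mathbf{R}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\J}{\mathcal{J}}
\newcommand{\tr}{\operatorname{tr}}

\begin{document}

\begin{frontmatter}

\title{Nearly exact rates of convergence in the high-dimensional martingale central limit theorem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For real martingales with differences bounded by $\epsilon$ and conditional variance one, the exact Berry-Esseen rate is $\epsilon|\log\epsilon|$. We prove that, up to logarithmic factors, the same rate holds over the hyperrectangles of $\R^d$, with no nondegeneracy assumption on the covariance matrix. For $n$ differences of size $n^{-1/2}$ the bound is $Cn^{-1/2}\log^{5/2}(2d)\log^2(2n)$, with an absolute constant $C$. This improves the rate $n^{-1/4}$ known for high-dimensional martingales. For independent vectors it gives the rate $n^{-1/2}$, up to logarithms, for every covariance matrix. We also extend the Heyde-Brown-Haeusler inequality to high dimension.
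\end{abstract}

\begin{keyword}
Martingales, High-dimensional central limit theorem, Berry-Esseen bounds, Degenerate covariance, Log-concavity
\MSC Primary 60G42; 60F05; Secondary 60E15
\end{keyword}

\end{frontmatter}

\section{Introduction}

Let $(\xi_i,\F_i)_{i=1,\dots,n}$ be square integrable martingale differences with values in $\R^d$, and let $\F_0$ be trivial. Write
\[
X_k=\sum_{i=1}^k\xi_i,\qquad V_i=\E[\xi_i\xi_i^{\top}|\F_{i-1}],\qquad \langle X\rangle_k=\sum_{i=1}^kV_i .
\]
Fix a covariance matrix $\Sigma$ with $\Sigma_{jj}=1$ for all $j$, and let $Z\sim\mathcal N(0,\Sigma)$. The Kolmogorov distance between a random vector $X$ and $Z$ is
\[
D(X)=\sup_{b\in\R^d}\big|\PP(X\le b)-\PP(Z\le b)\big|,
\]
where vectors are compared coordinate by coordinate. We study how fast $D(X_n)$ tends to zero.

For $d=1$ the answer is known. Heyde and Brown \cite{HB70} and Haeusler \cite{H88} proved that, for $p>1$,
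\begin{equation}\label{hb}
D(X_n)\le C_p\Big(\E\big[|\langle X\rangle_n-1|^p\big]+\sum_{i=1}^n\E\big[|\xi_i|^{2p}\big]\Big)^{1/(2p+1)},
\end{equation}
and Haeusler showed that the exponent is exact. When $|\xi_i|\le\epsilon$ and $|\langle X\rangle_n-1|\le\delta^2$, work of Bolthausen \cite{B82} and Grama (see \cite{GH00}) leads to
\begin{equation}\label{fan}
D(X_n)\le C\big(\epsilon|\log\epsilon|+\delta\big).
\end{equation}
Fan \cite{F19} obtained (\ref{fan}) under a conditional third moment condition. An example of Bolthausen shows that $\epsilon|\log\epsilon|$ cannot be improved. Thus the exact rate for differences of size $n^{-1/2}$ is $n^{-1/2}\log n$.

In statistical applications $d$ is often much larger than $n$, and one needs bounds that involve $d$ only through $\log d$. Chernozhukov, Chetverikov and Kato \cite{CCK13,CCK17} established such bounds for independent summands. For $\xi_i=Y_i/\sqrt n$ with $Y_i$ independent and with coordinates bounded by $B$, the result of Chernozhukov, Chetverikov, Kato and Koike \cite{CCKK22} gives
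\begin{equation}\label{cckk}
D(X_n)\le C\Big(\frac{B^2\log^5(2dn)}{n}\Big)^{1/4}
\end{equation}
for every $\Sigma$. Rates close to $n^{-1/2}$ were found by Fang and Koike \cite{FK21}, Lopes \cite{L22}, Kuchibhotla and Rinaldo \cite{KR20}, and Chernozhukov, Chetverikov and Koike \cite{CCK23}. These rates require the smallest eigenvalue of $\Sigma$ to be bounded below. Fang, Koike, Liu and Zhao \cite{FKLZ23} allowed singular matrices, under lower bounds on their small principal minors. Such assumptions fail when coordinates are strongly correlated, for example when $X_n$ is an empirical process on a fine grid. To our knowledge, it has remained open whether $n^{-1/2}$ is the correct rate, up to logarithms, for arbitrary $\Sigma$. This is so even for bounded i.i.d.\ vectors.

Less is known for martingales. After the work of Belloni and Oliveira \cite{BO18}, Kojevnikov and Song \cite{KS22} and recently Wu, Le, Kuchibhotla and Rinaldo \cite{WLKR26} obtained bounds of order $n^{-1/4}$ with logarithmic dependence on $d$. For Wasserstein distances, see Fang, Koike and Su \cite{FKS26}.

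We show that (\ref{fan}) holds in every dimension and for every $\Sigma$, at the cost of logarithmic factors. In particular, if the coordinates of the $\xi_i$ are bounded by $B/\sqrt n$ and $\langle X\rangle_n=\Sigma$, then
\begin{equation}\label{ours}
D(X_n)\le C\Big(\frac{B^2\log^5(2d)}{n}\Big)^{1/2}\log^2(2n).
\end{equation}
Apart from powers of $\log n$, this is the square of the bound (\ref{cckk}), and it does not need independence. We also extend (\ref{hb}).

Several tools in the proof are standard. We replace the future of the martingale by a Gaussian vector carrying the remaining conditional covariance, as in \cite{B82,GH00,BO18}. We smooth by Gibbs (softmax) weights, as in \cite{C05,CCK13}. We also use the classical relation between entropy and Fisher information, and Nazarov's argument \cite{N03} on Gaussian surface area.

The new idea is to exploit the log-concavity of products of Gibbs weights. A translate of such a product is a linear combination of other such products at the original point. Hence the whole Taylor remainder in Lindeberg's method is dominated by a predictable nonnegative quadratic form in $\xi_i$, and only $V_i$ enters its mean. A small change in the variance of the Gaussian future absorbs this remainder. The outcome is a \emph{relative} error of order $\epsilon/\tau$, up to logarithms, for boundary layers of width $\tau$. These layers have probability of order $\tau$, so each dyadic width contributes about $\epsilon$.

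Section \ref{sec2} contains the results and Section \ref{sec3} their proofs. Two lemmas on Gaussian measures and smoothing are proved in the Appendix.

The letters $C$ and $c$ stand for positive absolute constants that may change from line to line. We write $|x|_\infty=\max_j|x_j|$, $\|\cdot\|$ for the operator norm, $\preceq$ for the order of symmetric matrices, and
\[
L=\log(2d).
\]

\section{Main Results}\label{sec2}

Our first theorem uses two conditions.
\begin{description}
\item[(A1)] For some $\epsilon\in(0,\frac12]$, we have $|\xi_i|_\infty\le\epsilon$ a.s.\ for $1\le i\le n$.
\item[(A2)] For some $\delta\ge0$, we have $\|\langle X\rangle_n-\Sigma\|\le\delta^2$ a.s.
\end{description}
Some remarks clarify their scope.
\begin{enumerate}
\item The matrix $\Sigma$ may have any rank. Its unit diagonal is a normalization, since the coordinates can be rescaled separately.
\item Only the sum of the matrices $V_i$ is constrained. Each of them may be random and singular, and they need not commute.
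\item Independent centered summands, identically distributed or not, satisfy (A2) with $\delta=0$ when $\Sigma$ is the covariance matrix of their sum.
\item A polytope with $d$ facets is the preimage of an orthant of $\R^d$ under a linear map. As $\Sigma$ may be singular, the results apply to polytopes in any dimension, with (A1) imposed on the normalized linear forms defining the facets. In particular, hyperrectangles are handled by passing to $(X_k,-X_k)\in\R^{2d}$.
\end{enumerate}

\begin{theorem}\label{th1}
Under conditions (A1) and (A2),
\begin{equation}\label{main}
D(X_n)\le C\Big(\epsilon\,\log^{5/2}(2d)\,\log^2\frac{\min\{n,d\}}{\epsilon}+\delta\log(2d)\Big).
\end{equation}
\end{theorem}

The first power of $\epsilon$ is exact, and one logarithm in $\epsilon$ is necessary, by Bolthausen's example. Fang and Koike \cite{FK21} showed that the distance can be of order $n^{-1/2}\log^{3/2}d$ for independent vectors with independent coordinates. We do not determine the exact powers of the logarithms. For $d=1$, (\ref{main}) is weaker than (\ref{fan}) by a factor $|\log\epsilon|$.

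Both conditions can be removed at the price of two additional terms.

\begin{theorem}\label{th2}
For every square integrable martingale, every $\epsilon\in(0,\frac12]$ and every $\delta\ge0$,
\begin{align*}
D(X_n)\le C\Big(&\epsilon\,\log^{5/2}(2d)\,\log^2\frac{\min\{n,d\}}{\epsilon}+\delta\log(2d)\\
&+\frac1{\epsilon^2}\sum_{i=1}^n\E\big[|\xi_i|_\infty^2\mathbf 1_{\{|\xi_i|_\infty>\epsilon\}}\big]+\PP\big(\|\langle X\rangle_n-\Sigma\|>\delta^2\big)\Big).
\end{align*}
\end{theorem}

The next corollary treats the usual setting of high-dimensional statistics.

\begin{corollary}\label{co1}
Let $Y_1,\dots,Y_n$ be independent centered vectors in $\R^d$ such that $n^{-1}\sum_i\E[Y_iY_i^\top]=\Sigma$. More generally, let them be martingale differences with $n^{-1}\sum_i\E[Y_iY_i^\top|\F_{i-1}]=\Sigma$ a.s. Put
\[
\varrho_n=\sup_{H}\Big|\PP\Big(\frac1{\sqrt n}\sum_{i=1}^nY_i\in H\Big)-\PP(Z\in H)\Big|,
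\]
where $H$ ranges over all hyperrectangles.
\begin{itemize}
\item If $|Y_i|_\infty\le B$ a.s.\ for all $i$, then
\[
\varrho_n\le C\,\frac{B\log^{5/2}(2d)\log^2(2n)}{\sqrt n}.
\]
\item If $\E[\exp(|Y_{ij}|/B)]\le2$ for all $i,j$, then
\[
\varrho_n\le C\,\frac{B\log(2dn)\log^{5/2}(2d)\log^2(2n)}{\sqrt n}.
\]
\end{itemize}
\end{corollary}

With finitely many moments we obtain a version of (\ref{hb}).

\begin{corollary}\label{co2}
For every $p\ge1$,
\[
D(X_n)\le C\log^{5/2}(2d)\log^2(2n)\Big(\E\big[\|\langle X\rangle_n-\Sigma\|^p\big]+\sum_{i=1}^n\E\big[|\xi_i|_\infty^{2p}\big]\Big)^{1/(2p+1)}.
\]
\end{corollary}

For martingales the exponent $1/(2p+1)$ is exact already when $d=1$; see Haeusler \cite{H88} and Mourrat \cite{M13}. We do not claim that it is exact for independent summands.

\section{Proofs of Theorems}\label{sec3}

We use Pr\'ekopa's theorem \cite{P73} in the following form: the convolution of a log-concave function with a possibly degenerate Gaussian measure is log-concave.

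\subsection{A comparison inequality for Gibbs weights}

Given real numbers $b_1,\dots,b_m$, define on $\R^m$ the weights
\[
w_p(x)=\frac{e^{x_p-b_p}}{\sum_{q=1}^me^{x_q-b_q}},\qquad p=1,\dots,m.
\]
They are log-concave and add up to one. In the next proposition the martingale takes values in $\R^m$, and the diagonal of $\Sigma$ is not normalized.

\begin{proposition}\label{prop1}
Assume that $|\xi_i|_\infty\le\lambda$ and $\langle X\rangle_n=\Sigma$ a.s. Let $A\subseteq\{1,\dots,m\}$ and $\omega\in(0,1]$, and put
\[
g=\sum_{p\in A}w_p,\qquad G(a)=\E[g(\sqrt aZ)],\qquad \kappa=216\lambda,
\]
\[
\Theta=\sum_{i=1}^n\E\big[\max_p(V_i)_{pp}\big],\qquad \ell_*=\log\frac{2+\Theta}{\omega}.
\]
There is an absolute constant $c_0>0$ such that, if $\lambda\ell_*^2\log(2m)\le c_0$, then $\kappa\le\frac12$ and
\begin{align}
\E[g(X_n)]&\ge G(1+\kappa)-C\lambda\big(\ell_*\log(2m)\,G(1+\kappa)+\omega\big),\label{low}\\
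\E[g(X_n)]&\le G(1-\kappa)+C\lambda\big(\ell_*\log(2m)\,G(1-\kappa)+\omega\big).\label{up}
\end{align}
\end{proposition}

\noindent\emph{Proof.} Since $\ell_*\ge\log2$, a small $c_0$ ensures $\kappa\le\frac12$. Fix $a\in\{1-\kappa,1+\kappa\}$.

\medskip
\emph{\textbf{a)} Products of weights.}
For a word $J=(p_1,\dots,p_s)$ in the letters $1,\dots,m$, put $w_J=w_{p_1}\cdots w_{p_s}$. Write $JK$ for concatenation and $|K|$ for length. Let $\J_s$ be the set of words of length $s$ whose first letter is in $A$. Then
\begin{equation}\label{sum}
\sum_{|K|=k}w_{JK}=w_J,\qquad \sum_{J\in\J_s}w_J=g .
\end{equation}
Let $|\cdot|_1$ denote the sum of the absolute values of the entries of a vector or matrix. With $w=(w_1,\dots,w_m)$ and the canonical basis $(e_p)$, we have $\nabla\log w_p=e_p-w$ and $\nabla^2\log w_p=ww^\top-\operatorname{diag}(w)$. Hence, for $|J|=s$,
\begin{equation}\label{crude}
|\nabla w_J|_1\le2s\,w_J,\qquad |\nabla^2w_J|_1\le6s^2w_J .
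\end{equation}

For $1\le i\le n$ and $u\in[0,1]$, the matrix $\Gamma_{i,u}=\Sigma-\langle X\rangle_{i-1}-uV_i$ is nonnegative and $\F_{i-1}$-measurable. Define
\[
W_J^{i,u}(y)=\int w_J(y+z)\,\mathcal N(0,a\Gamma_{i,u})(dz).
\]
These functions are positive and log-concave, and they inherit (\ref{crude}) and the first identity in (\ref{sum}). We suppress $i$ and $u$, and write $W_J$, $x=X_{i-1}$, $\xi=\xi_i$, $V=V_i$. For a random quantity $Q$ depending on $i$, $u$ and a further parameter $v\in[0,1]$, set
\[
\A[Q]=\sum_{i=1}^n\int_0^1\!\!\int_0^1\E[Q]\,du\,dv .
\]
For an $\F_{i-1}$-measurable matrix $M$ we have $\A[\xi^\top M\xi]=\A[\tr(VM)]$.

Introduce the $\F_{i-1}$-measurable matrices
\[
P_J=\frac{\nabla W_J(x)\nabla W_J(x)^\top}{W_J(x)},\qquad M_J=2P_J-\nabla^2W_J(x).
\]
Log-concavity says that $\nabla^2W_J(x)\preceq P_J$. Consequently
\begin{equation}\label{dom}
0\preceq P_J\preceq M_J,\qquad \pm\nabla^2W_J(x)\preceq M_J .
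\end{equation}
Put
\[
I_s=\sum_{J\in\J_s}\A[\tr(VP_J)],\qquad T_s=\sum_{J\in\J_s}\A[\tr(VM_J)],
\]
\[
\Delta=\sum_{J\in\J_s}\A[\tr(V\nabla^2W_J(x))].
\]
By (\ref{sum}), $\Delta$ does not depend on $s$, and
\begin{equation}\label{TI}
T_s=2I_s-\Delta .
\end{equation}
The Cauchy-Schwarz inequality gives $P_J\preceq\sum_qP_{Jq}$, so $I_s$ and $T_s$ are nondecreasing in $s$. By (\ref{crude}), $0\le T_s\le14s^2\Theta$.

Choose $r\ge1$ maximizing $2^{-r}(T_r+\omega)$, and put $T=T_r+\omega$. Then
\begin{equation}\label{level}
T_{s+k}\le2^kT\qquad\text{for }1\le s\le r,\ k\ge0 .
\end{equation}
Moreover $2^{-r}(14r^2\Theta+\omega)\ge\omega/2$, whence $r\le C\ell_*$. Taking $c_0$ small, we may assume that $2r\lambda\le\frac14$.

\medskip
\emph{\textbf{b)} Control of translates.}
Let $1\le s\le r$, $J=(p_1,\dots,p_s)\in\J_s$, $\eta=2s\lambda$ and $|h|_\infty\le\lambda$. For every $y$,
\[
w_J(y+h)=w_J(y)\,e^{h_{p_1}+\dots+h_{p_s}}\Big(1+\sum_q(e^{h_q}-1)w_q(y)\Big)^{-s}.
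\]
Expand the last factor in a binomial series, and use $|\binom{-s}{k}|\le s^k$ and $|e^{h_q}-1|\le2\lambda$. This gives
\begin{equation}\label{shift}
w_J(y+h)-w_J(y)=\sum_{k\ge0}\sum_{|K|=k}c_{J,K}(h)\,w_{JK}(y),\qquad |c_{J,K}(h)|\le\gamma_{|K|},
\end{equation}
where $\gamma_0=\eta$ and $\gamma_k=2\eta^k$ for $k\ge1$. Note that $\sum_k\gamma_k\le1$.

The coefficients in (\ref{shift}) do not depend on $y$. By (\ref{sum}) and (\ref{crude}), the series converges uniformly together with its first two derivatives. So (\ref{shift}) also holds with $W$ in place of $w$, and it may be differentiated twice. Define
\[
H_J=\sum_{k\ge0}\gamma_k\sum_{|K|=k}M_{JK}.
\]
This matrix is $\F_{i-1}$-measurable, does not depend on $h$, and satisfies $\eta M_J\preceq H_J$. For all $|h|_\infty\le\lambda$ we have
\begin{gather}
e^{-\eta}\le W_J(x+h)/W_J(x)\le e^{\eta},\label{s0}\\
\big((\nabla W_J(x+h)-\nabla W_J(x))\cdot\xi\big)^2\le W_J(x)\;\xi^\top H_J\xi,\label{s1}\\
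\pm\big(\nabla^2W_J(x+h)-\nabla^2W_J(x)\big)\preceq H_J .\label{s2}
\end{gather}
Indeed, (\ref{s0}) follows from (\ref{crude}), and (\ref{s2}) from (\ref{shift}) and (\ref{dom}). For (\ref{s1}), apply the Cauchy-Schwarz inequality to the gradient of (\ref{shift}), using $P_{JK}\preceq M_{JK}$ and $\sum_K\gamma_{|K|}W_{JK}(x)\le W_J(x)$. Finally, (\ref{level}) gives
\begin{equation}\label{R}
\sum_{J\in\J_s}\A[\tr(VH_J)]=\sum_{k\ge0}\gamma_kT_{s+k}\le9\eta T=18s\lambda T .
\end{equation}

\medskip
\emph{\textbf{c)} Interpolation.}
Let $\psi\in C^2[0,1]$. As $i$ and $u$ increase, $\psi(W_J^{i,u}(X_{i-1}+\sqrt u\,\xi_i))$ moves continuously from $\psi(\E[w_J(\sqrt aZ)])$ to $\psi(w_J(X_n))$. Differentiate in $u$, using the heat equation $\partial_uW_J=-\frac a2\tr(V\nabla^2W_J)$. Put
\[
y=x+v\sqrt u\,\xi,\qquad y'=x+\sqrt u\,\xi .
\]
Since $\E[\nabla(\psi\circ W_J)(x)\cdot\xi]=0$, we have
\[
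\frac1{\sqrt u}\,\E\big[\nabla(\psi\circ W_J)(y')\cdot\xi\big]=\int_0^1\E\big[\xi^\top\nabla^2(\psi\circ W_J)(y)\,\xi\big]dv .
\]
Therefore
\begin{equation}\label{ito}
2\E[\psi(w_J(X_n))]-2\psi(\E[w_J(\sqrt aZ)])=\A\big[\psi''(W_J(y))(\nabla W_J(y)\cdot\xi)^2\big]+\A[Q_J],
\end{equation}
where
\[
Q_J=\psi'(W_J(y))\,\xi^\top\nabla^2W_J(y)\xi-a\,\psi'(W_J(y'))\tr(V\nabla^2W_J(y')).
\]

Suppose that $0\le\psi'\le\Lambda$ for some $\Lambda\ge1$, and that $|\psi'(z)-\psi'(z')|\le|\log(z/z')|$ on $(0,1]$. By (\ref{dom}), (\ref{s0}) and (\ref{s2}), for $|h|_\infty\le\lambda$,
\[
\pm\Big(\psi'(W_J(x+h))\nabla^2W_J(x+h)-\psi'(W_J(x))\nabla^2W_J(x)\Big)\preceq\Lambda H_J+\eta M_J\preceq2\Lambda H_J .
\]
Apply this at $y$ and at $y'$. Since $1+a\le3$, (\ref{R}) yields, for $s\le r$,
\begin{equation}\label{Q}
\Big|\sum_{J\in\J_s}\A\Big[Q_J+(a-1)\psi'(W_J(x))\tr(V\nabla^2W_J(x))\Big]\Big|\le108\,s\lambda\Lambda T .
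\end{equation}
For $\psi(z)=z$, $\Lambda=1$ and $s=1$, (\ref{ito}) and (\ref{Q}) give
\begin{equation}\label{lin}
\big|2\E[g(X_n)]-2G(a)+(a-1)\Delta\big|\le108\lambda T=\tfrac12\kappa T .
\end{equation}

\medskip
\emph{\textbf{d)} Control of $I_r$.}
Now take $s=r$ and
\[
\beta=\frac{\omega}{4r^2m^r(1+\Theta)},\qquad \psi(z)=\int_0^z\log\frac2{t+\beta}\,dt,\qquad \Lambda=\log\frac2\beta .
\]
The assumptions of step c) hold, and $\Lambda\le C\ell_*\log(2m)$. Also $\psi''(z)=-1/(z+\beta)$ and $0\le\psi(z)\le\Lambda z$. Sum (\ref{ito}) over $\J_r$, and use (\ref{sum}), (\ref{dom}) and (\ref{Q}). We obtain
\begin{equation}\label{ent}
\sum_{J\in\J_r}\A\Big[\frac{(\nabla W_J(y)\cdot\xi)^2}{W_J(y)+\beta}\Big]\le2\Lambda G(a)+\kappa\Lambda T+108\,r\lambda\Lambda T .
\end{equation}
To return from $y$ to $x$, use $z^{-1}\le(z+\beta)^{-1}+\beta z^{-2}$ together with (\ref{s0}) and (\ref{s1}):
\[
\xi^\top P_J\xi\le3\,\frac{(\nabla W_J(y)\cdot\xi)^2}{W_J(y)+\beta}+2\,\xi^\top H_J\xi+\beta\,(\nabla\log W_J(x)\cdot\xi)^2 .
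\]
By (\ref{crude}), the last term contributes at most $4r^2m^r\beta\Theta\le\omega$ after applying $\A$ and summing over $J$. With (\ref{R}) and (\ref{ent}) this gives
\[
I_r\le6\Lambda G(a)+Cr\lambda\Lambda T+\omega\le6\Lambda G(a)+\tfrac14T+\omega .
\]
The last inequality holds for small $c_0$, because $r\lambda\Lambda\le C\lambda\ell_*^2\log(2m)$.

\medskip
\emph{\textbf{e)} Conclusion.}
By (\ref{TI}), $T=2I_r-\Delta+\omega$. Hence
\begin{equation}\label{Delta}
\Delta+\tfrac12T\le12\Lambda G(a)+3\omega .
\end{equation}
If $a=1+\kappa$, then (\ref{lin}) gives $2\E[g(X_n)]-2G(a)\ge-\kappa(\Delta+\frac12T)$. If $a=1-\kappa$, it gives $2\E[g(X_n)]-2G(a)\le\kappa(\Delta+\frac12T)$. Inserting (\ref{Delta}) proves (\ref{low}) and (\ref{up}). \qed

\subsection{The case $\langle X\rangle_n=\Sigma$}

We return to $\R^d$ and to a matrix $\Sigma$ with unit diagonal. Write $F(b)=\PP(Z\le b)$.

\begin{proposition}\label{prop2}
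Assume (A1) and $\langle X\rangle_n=\Sigma$ a.s. Let $\vartheta\ge1$ be such that $\sum_i\E[\max_j(V_i)_{jj}]\le\vartheta$, and put $\ell=\log(\vartheta/\epsilon)$. Then
\[
D(X_n)\le C\epsilon\,\ell^2L^{5/2}.
\]
\end{proposition}

\noindent\emph{Proof.} Let $E_0,\dots,E_d$ be independent standard exponential variables, independent of everything else, and put $U_j=\log(E_j/E_0)$. Then $\PP(|U_j|>t)\le2e^{-t}$, so $\E[|U|_\infty^2]\le CL^2$. Fix $b\in\R^d$. For $\tau>0$, conditioning on $E_0$ shows that
\[
f_\tau(x):=\Big(1+\sum_{j=1}^de^{(x_j-b_j)/\tau}\Big)^{-1}=\PP(x\le b+\tau U).
\]
Let $\tau_0=C_1\epsilon\ell^2L$, where the absolute constant $C_1$ is large. In particular $\tau_0\ge2\epsilon$.

\medskip
\emph{\textbf{a)} One scale.} We claim that, for every $\tau\ge\tau_0$,
\begin{equation}\label{scale}
\big|\E[(f_\tau-f_{2\tau})(X_n)]-\E[(f_\tau-f_{2\tau})(Z)]\big|\le C\epsilon\,\ell L^{5/2}.
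\end{equation}
Write $f_\tau-f_{2\tau}=g^+-g^-$, where
\[
g^+=f_\tau(1-f_{2\tau}),\qquad g^-=(1-f_\tau)f_{2\tau}.
\]
Put $x_0=b_0=0$, and consider the $m=(d+1)^2$ Gibbs weights proportional to
\[
\exp\Big(\frac{x_j-b_j}{\tau}+\frac{x_k-b_k}{2\tau}\Big),\qquad 0\le j,k\le d .
\]
The function $g^+$ is the sum of the weights with $j=0$, $k\ge1$. The function $g^-$ is the sum of those with $j\ge1$, $k=0$.

Apply Proposition \ref{prop1} to the image of the martingale under the linear map $x\mapsto(x_j/\tau+x_k/(2\tau))_{j,k}$, with $\lambda=3\epsilon/(2\tau)$ and $\omega=\epsilon$. Here $\Theta\le9\vartheta/(4\tau^2)\le\vartheta\epsilon^{-2}$. Thus $\ell_*\le C\ell$ and $\log(2m)\le CL$, and the smallness assumption holds if $C_1$ is large enough.

It remains to estimate $G^\pm(a)=\E[g^\pm(\sqrt aZ)]$. Let $U'$ be an independent copy of $U$, let $\wedge$ denote the coordinatewise minimum, and put $t=a^{-1/2}$. Then
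\[
G^+(a)=\E\Big[F\big(t(b+\tau U)\big)-F\big(t(b+\tau(U\wedge2U'))\big)\Big].
\]
The same formula holds for $G^-$, with $2U'$ replacing $U$ in the first term. By Lemma \ref{lemG}, for $|a-1|\le\frac12$,
\[
G^\pm(a)\le C\tau L^{3/2},\qquad |G^\pm(a)-G^\pm(1)|\le C|a-1|\,\tau L^{5/2}.
\]
Now (\ref{low}) and (\ref{up}) give
\[
\big|\E[g^\pm(X_n)]-G^\pm(1)\big|\le C\frac\epsilon\tau\big(\tau L^{5/2}+\ell L\cdot\tau L^{3/2}+\epsilon\big)\le C\epsilon\,\ell L^{5/2},
\]
which proves (\ref{scale}).

\medskip
\emph{\textbf{b)} Summation over scales.}
Let $\tau_*$ be the first of the numbers $2^k\tau_0$, $k\ge0$, that is at least $1/\epsilon$. It is reached after at most $C\ell$ doublings.

Since $e^z\le1+z+z^2$ for $|z|\le1$, the processes $\exp(\pm X_{k,j}-(\langle X\rangle_k)_{jj})$ are supermartingales. So $\E[e^{\pm X_{n,j}}]\le e$, and $\E[|X_n|_\infty]\le L+1$. The same bound holds for $Z$. As $|f_\tau(x)-f_\tau(0)|\le|x|_\infty/\tau$, we get
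\[
\big|\E[f_{\tau_*}(X_n)]-\E[f_{\tau_*}(Z)]\big|\le C\epsilon L .
\]
Adding (\ref{scale}) over the intermediate scales gives, uniformly in $b$,
\[
\big|\PP(X_n-\tau_0U\le b)-\E[F(b+\tau_0U)]\big|\le C\epsilon\,\ell^2L^{5/2}.
\]
By (\ref{naz}), $|\E[F(b+\tau_0U)]-F(b)|\le C\tau_0L^{3/2}$. Thus $D(X_n-\tau_0U)\le C\epsilon\ell^2L^{5/2}$. Lemma \ref{lemS}, applied with $r=C\tau_0L$, finishes the proof. \qed

\subsection{Proof of Theorems \ref{th1} and \ref{th2}}

Theorem \ref{th1} is a special case of Theorem \ref{th2}. In proving the latter we may assume $\epsilon\le\frac14$ and $\delta\le1$, since otherwise the bound is trivial. We truncate the martingale and then complete its conditional covariance, following Bolthausen \cite{B82}.

Let $\mathbf 1_i$ be the indicator of $\{|\xi_i|_\infty>\epsilon\}$, and put
\[
\xi_i'=\xi_i(1-\mathbf 1_i)+\E[\xi_i\mathbf 1_i|\F_{i-1}],\qquad R=\sum_{i=1}^n\E\big[|\xi_i|_\infty^2\mathbf 1_i\big|\F_{i-1}\big].
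\]
The $\xi_i'$ are martingale differences with $|\xi_i'|_\infty\le2\epsilon$. Denote their partial sums by $X_k'$ and their conditional covariances by $V_i'$. Then
\[
V_i'\preceq V_i,\qquad (V_i')_{jj}\le\epsilon^2,\qquad \sum_{i=1}^n(V_i-V_i')_{jj}\le2R .
\]
Let $\Sigma'=\Sigma+\delta^2\mathrm{Id}$ and $\nu=\max\{k\le n:\langle X'\rangle_k\preceq\Sigma'\}$. The event $\{i\le\nu\}$ belongs to $\F_{i-1}$. The matrix $\Gamma=\Sigma'-\langle X'\rangle_\nu$ is nonnegative, with diagonal entries at most $2$.

Stop $X'$ at $\nu$. After time $n$, append $N$ differences $N^{-1/2}\Gamma^{1/2}\zeta_k$, where the $\zeta_k$ are independent of each other and of $\F_n$, and uniform on $\{-1,1\}^d$. For $N\ge2d/\epsilon^2$ their coordinates are bounded by $\epsilon$. Call $X''$ the terminal value of the resulting martingale.

The total conditional covariance of this martingale equals $\Sigma'$. The sum over all its steps of the largest diagonal entry of the conditional covariance is at most
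\[
\min\{n\epsilon^2,\tr\Sigma'\}+2\le4\min\{n,d\}.
\]
Apply Proposition \ref{prop2} after dividing by $\sqrt{1+\delta^2}$. By (\ref{naz}), the distribution functions of $\mathcal N(0,\Sigma')$ and $\mathcal N(0,\Sigma)$ differ by at most $C\delta L$. Hence
\begin{equation}\label{Xpp}
D(X'')\le C\Big(\epsilon L^{5/2}\log^2\frac{\min\{n,d\}}\epsilon+\delta L\Big).
\end{equation}

Consider the $\F_n$-measurable event
\[
\Omega_0=\Big\{\max_i|\xi_i|_\infty\le\epsilon,\ \ R\le\epsilon^2,\ \ \|\langle X\rangle_n-\Sigma\|\le\delta^2\Big\}.
\]
Markov's inequality gives
\begin{equation}\label{bad}
\PP(\Omega_0^c)\le2\epsilon^{-2}\E[R]+\PP\big(\|\langle X\rangle_n-\Sigma\|>\delta^2\big).
\end{equation}
On $\Omega_0$ we have $\nu=n$, $|X_n-X_n'|_\infty\le R/\epsilon\le\epsilon$ and $\Gamma_{jj}\le2\delta^2+2\epsilon^2$. Given $\F_n$, the $j$th coordinate of $X''-X_\nu'$ is a Rademacher sum of variance $\Gamma_{jj}$. Hoeffding's inequality therefore yields
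\[
\E\big[|X''-X_n|_\infty^2\big|\F_n\big]\le C(\epsilon+\delta)^2L\qquad\text{on }\Omega_0 .
\]
The theorem follows from Lemma \ref{lemS}, (\ref{Xpp}) and (\ref{bad}). \qed

\subsection{Proof of Corollary \ref{co1}}

Take $\xi_i=(Y_i,-Y_i)/\sqrt n\in\R^{2d}$ and $\delta=0$. Whenever the value of $\epsilon$ chosen below exceeds $\frac12$, the claim is trivial.

In the bounded case $B\ge1$, and we apply Theorem \ref{th1} with $\epsilon=B/\sqrt n$.

In the second case $B\ge2^{-1/2}$. Put $K=4\log(2dn)$, $\epsilon=KB/\sqrt n$ and $t_i=|Y_i|_\infty/B$. Since $\E[e^{t_i}]\le2d$, the third term in Theorem \ref{th2} equals
\[
K^{-2}\sum_{i=1}^n\E[t_i^2\mathbf 1_{\{t_i>K\}}]\le Cnd\,e^{-K/2}\le C/n .
\]
In both cases $\log(\min\{n,2d\}/\epsilon)\le C\log(2n)$, and the stated bounds follow. \qed

\subsection{Proof of Corollary \ref{co2}}

Let $\mathcal L$ be the sum of moments in the statement, and take $\epsilon=\delta=\mathcal L^{1/(2p+1)}$. We may assume $\epsilon\le\frac12$. Then $\E[|(\langle X\rangle_n)_{11}-1|]\le\mathcal L^{1/p}\le\frac14$, so $\E[\xi_{i1}^2]\ge3/(4n)$ for some $i$. It follows that $\epsilon^2\ge\mathcal L^{1/p}\ge3/(4n)$, and so $\log(\min\{n,d\}/\epsilon)\le C\log(2n)$. By Markov's inequality, each of the last two terms in Theorem \ref{th2} is at most $\mathcal L\epsilon^{-2p}=\epsilon$. \qed

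\section*{Appendix}
\setcounter{lemma}{0}
\renewcommand{\thelemma}{A.\arabic{lemma}}

Here $F(b)=\PP(Z\le b)$, where $\Sigma$ has unit diagonal. Inequality (\ref{naz}) below is due to Nazarov \cite{N03}; see \cite{CCK17} for this form. We prove (\ref{dil}) by applying his argument to faces of codimension two as well. Faces of higher codimension were also used in \cite{FKLZ23}.

\begin{lemma}\label{lemG}
For all $b,b'\in\R^d$ and $t>0$,
\begin{gather}
|F(b)-F(b')|\le C\sqrt L\,|b-b'|_\infty,\label{naz}\\
\big|\big(F(tb)-F(tb')\big)-\big(F(b)-F(b')\big)\big|\le C|t-1|\,L^{3/2}|b-b'|_\infty .\label{dil}
\end{gather}
\end{lemma}

\noindent\emph{Proof.} Replacing $\Sigma$ by $(1-s)\Sigma+s\,\mathrm{Id}$ and letting $s\to0$, we may assume that $\Sigma$ is invertible. Then $F$ is smooth. Put $F_j=\partial_jF$, $F_{jk}=\partial_j\partial_kF$ and $\mathcal D=\sum_kb_k\partial_k$. We shall prove that, at every point $b$,
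\begin{equation}\label{goal}
\sum_jF_j\le C\sqrt L,\qquad \sum_j|\mathcal DF_j|\le CL^{3/2}.
\end{equation}
The first bound gives (\ref{naz}). With $b^s=b'+s(b-b')$ we have
\[
\frac d{dt}\big(F(tb)-F(tb')\big)=\int_0^1\sum_j(b_j-b_j')\,(F_j+\mathcal DF_j)(tb^s)\,ds ,
\]
so (\ref{goal}) also gives (\ref{dil}).

Let $\gamma$ denote standard Gaussian measure on $\R^d$ or on a subspace, and let $\varphi$ be the standard normal density. Choose linearly independent unit vectors $u_j$ with $u_j\cdot u_k=\Sigma_{jk}$. Then $F(b)=\gamma(K)$, where $K=\{y:y\cdot u_j\le b_j\text{ for all }j\}$.

For a set $S$ of one or two indices, let $K_S$ consist of the points of $K$ where exactly the constraints in $S$ are equalities. Write $K_S=p_S+K_S'$, with $p_S$ in the span of $\{u_j:j\in S\}$ and $K_S'$ in its orthogonal complement. Put $q_S=\gamma(K_S')$. The sets
\[
N_S=\Big\{y+\sum_{j\in S}t_ju_j:\ y\in K_S,\ t_j>0\Big\}
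\]
are pairwise disjoint, because the point of $K$ nearest to $y+\sum t_ju_j$ is $y$.

\medskip
\emph{Facets.} We have $F_j=\varphi(b_j)q_j$ and
\[
\gamma(N_j)=q_j\int_0^\infty\varphi(b_j+s)\,ds\ge\frac{cF_j}{1+|b_j|}.
\]
So the indices with $|b_j|\le3\sqrt L$ contribute at most $C\sqrt L$ to $\sum_jF_j$. The others contribute at most $d\,\varphi(3\sqrt L)\le1$. This is the first part of (\ref{goal}).

\medskip
\emph{Upper bound for $\sum_j\mathcal DF_j$.} The density $\phi$ of $Z$ satisfies $\Sigma\nabla\phi(z)=-z\phi(z)$. Integrating the $j$th component over $\{z_k\le b_k,\ k\ne j\}$ at $z_j=b_j$ gives $\sum_k\Sigma_{jk}F_{jk}=-b_jF_j$. Therefore
\[
\sum_j\mathcal DF_j=-\sum_jb_j^2F_j+\sum_{j<k}(b_j+b_k)(1-\Sigma_{jk})F_{jk}.
\]
Fix $j<k$, and write $p=p_{\{j,k\}}$, $q=q_{\{j,k\}}$ and $\Sigma_{jk}=\cos\theta$ with $\theta\in(0,\pi)$. Then
\[
F_{jk}=\frac{q\,e^{-|p|^2/2}}{2\pi\sin\theta},\qquad b_j+b_k=p\cdot(u_j+u_k)\le2|p|\cos\frac\theta2 .
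\]
Consequently
\begin{equation}\label{ridge}
(b_j+b_k)(1-\Sigma_{jk})F_{jk}\le\frac{|p|\,\theta\,q\,e^{-|p|^2/2}}{2\pi}.
\end{equation}
On the other hand, polar coordinates centered at $p$ give
\[
\gamma(N_{\{j,k\}})\ge\frac{\theta\,q\,e^{-|p|^2/2}}{2\pi}\int_0^\infty s\,e^{-s|p|-s^2/2}\,ds\ge\frac{c\,\theta\,q\,e^{-|p|^2/2}}{(1+|p|)^2}.
\]
If $|p|\le3\sqrt L$, the right side of (\ref{ridge}) is thus at most $CL^{3/2}\gamma(N_{\{j,k\}})$. Otherwise it is at most $Cd^{-2}$. Summing over the pairs, we get $\sum_j\mathcal DF_j\le CL^{3/2}$.

\medskip
\emph{Lower bound for each $\mathcal DF_j$.} Replacing $b$ by $tb$ replaces the convex set $K_j'$ by $tK_j'$. Let $\chi(x)=\gamma(K_j'-x)$ for $x\perp u_j$, and let $\mu$ be the barycenter of $\gamma$ conditioned on $K_j'$. The function $\chi$ is log-concave, so
\[
\frac d{dt}\gamma(tK_j')\Big|_{t=1}=\int_{K_j'}(d-1-|y|^2)\,\gamma(dy)=-\tr\nabla^2\chi(0)\ge-\frac{|\nabla\chi(0)|^2}{\chi(0)}=-q_j|\mu|^2 .
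\]
By Jensen's inequality, $e^{|\mu|^2}\le q_j^{-1}\int e^{\mu\cdot y}\gamma(dy)=q_j^{-1}e^{|\mu|^2/2}$, that is, $|\mu|^2\le2\log(1/q_j)$. Hence
\[
\mathcal DF_j\ge-F_j\Big(b_j^2+2\log\frac1{q_j}\Big)\ge-2F_j\log\frac1{F_j}\ge-2F_j\log d-\frac2d .
\]
The negative parts of the $\mathcal DF_j$ therefore add up to at most $CL^{3/2}$. Together with the upper bound, this completes the proof of (\ref{goal}). \qed

\medskip
The last lemma adapts Lemma 1 of Bolthausen \cite{B82} to orthants.

\begin{lemma}\label{lemS}
Let $X$ and $X'$ be random vectors in $\R^d$, and let $r>0$. Let $\mathcal G$ be a $\sigma$-field for which $X$ is measurable, and let $\Omega_0\in\mathcal G$. If $\E[|X'-X|_\infty^2|\mathcal G]\le r^2$ on $\Omega_0$, then
\[
D(X)\le C\big(D(X')+r\sqrt L+\PP(\Omega_0^c)\big).
\]
\end{lemma}

\noindent\emph{Proof.} Fix $b$ and put $M(x)=\max_j(x_j-b_j)$, so that $|M(x)-M(x')|\le|x-x'|_\infty$. By (\ref{naz}), $M(X')$ falls in a given interval of length $5r$ with probability at most $\Xi:=2D(X')+Cr\sqrt L$. On $\Omega_0$, Chebyshev's inequality gives $\PP(|X'-X|_\infty\le2r|\mathcal G)\ge\frac34$. Thus, for every interval $I$ of length $r$,
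\[
\PP\big(\Omega_0\cap\{M(X)\in I\}\big)\le\tfrac43\,\Xi .
\]
If exactly one of the events $\{X\le b\}$ and $\{X'\le b\}$ occurs, then $|X'-X|_\infty\ge|M(X)|$. On $\Omega_0\cap\{kr\le|M(X)|<(k+1)r\}$, this has conditional probability at most $\min\{1,k^{-2}\}$. Summing over $k\ge0$, we obtain
\[
|\PP(X\le b)-\PP(X'\le b)|\le C\,\Xi+\PP(\Omega_0^c),
\]
and the lemma follows. \qed

\end{document}
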